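\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title[On Hartshorne's G3 conjecture]{On meromorphic functions along subvarieties of at least half dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective manifold of dimension $n$ and $Y\subset X$ a local complete intersection with ample normal bundle, $2\dim Y\geq n$. We prove that every formal meromorphic function along $Y$ is rational on $X$. This is Hartshorne's G3 conjecture. The same argument shows that all meromorphic functions on a smoothly bounded domain in $X$ are rational if the Levi form of the boundary has at least $n/2$ negative eigenvalues everywhere. Both bounds are sharp. We also find the sharp bound for submanifolds whose normal bundle is nef and $q$-ample.
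\end{abstract}

\maketitle

\section{Introduction}

This paper concerns an extension problem of Hartogs--Levi type. We are given a meromorphic function on a piece of a projective manifold $X$, namely on an open subset or on the formal neighborhood of a subvariety $Y$, and we ask whether it is rational. The problem is tied to connectedness theorems, to Lefschetz theorems for fundamental groups, and to the cohomological dimension of $X\setminus Y$; see \cite{Bad, Har70, HM, Spe}.

Throughout, $X$ is a connected complex projective manifold of dimension $n\geq2$. For a nonempty closed subscheme $Y\subset X$ we denote by $\widehat X$ the formal completion of $X$ along $Y$, and by $K(\widehat X)$ its ring of meromorphic functions, that is, of global sections of the sheaf of total quotient rings of $\cO_{\widehat X}$. The following terms come from Hironaka and Matsumura \cite{HM}.

\begin{definition}
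The subscheme $Y$ is \textbf{G2} in $X$ if $K(\widehat X)$ is a finite field extension of $\C(X)$. It is \textbf{G3} in $X$ if $K(\widehat X)=\C(X)$.
\end{definition}

Let $Y$ be connected, of positive dimension, and a local complete intersection with ample normal bundle. Hartshorne proved that $Y$ is G2 \cite{Har68}. Whether it must be G3 depends on its dimension.

If $Y$ is a divisor, then it is the pull-back of an ample divisor under a birational morphism which is an isomorphism near $Y$, and it is G3 \cite{Har70}.

If $2\dim Y<n$, then $Y$ may lift to a nontrivial connected \'etale cover of $X$, and in this case it is not G3 (see Section \ref{examples}).

The remaining range is the subject of the following question. The affirmative answer is known as Hartshorne's G3 conjecture; see \cite[Chapter V]{Har70} and \cite{Bad}.

\begin{question}
Let $Y\subset X$ be a connected submanifold with ample normal bundle and $2\dim Y\geq n$. Is $Y$ G3 in $X$?
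\end{question}

For projective spaces and abelian varieties the answer follows from \cite{HM}; the analytic counterparts are due to Barth and Chow \cite{Barth, Chow}. The closest earlier work is that of Faltings on homogeneous spaces \cite{Fal}. In all these cases a group moves $Y$ inside $X$. In general no such motion is available: Fulton and Lazarsfeld found a surface with ample normal bundle in a fourfold no multiple of which moves \cite{FL}. Curvature methods also have limits here, since an ample bundle need not be Griffiths positive \cite{DX}, and $X\setminus Y$ need not have the expected convexity \cite{LW}.

There is a parallel question for open sets. If $\Omega\subset X$ is a smoothly bounded domain whose Levi form has a negative eigenvalue at each boundary point, then the meromorphic functions on $\Omega$ are algebraic over $\C(X)$, by a theorem of Andreotti \cite{And}. If all $n-1$ eigenvalues are negative, they are rational, because the other side of the boundary is a modification of a Stein space \cite{Gra}.

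We answer the Question and its analogue for open sets.

\begin{maintheorem}
Let $X$ be a connected complex projective manifold of dimension $n\geq2$.
\begin{enumerate}
\item Let $Y\subsetneq X$ be a local complete intersection of pure dimension $d$ with ample normal bundle. If $2d\geq n$, then $Y$ is G3 in $X$.
\item Let $\Omega=\{\rho<0\}\subset X$ be a nonempty open set with smooth boundary. If the Levi form of the defining function $\rho$ has at least $n/2$ negative eigenvalues on the complex tangent space at every point of $\partial\Omega$, then every meromorphic function on $\Omega$ is the restriction of a rational function on $X$.
\end{enumerate}
\end{maintheorem}

Part (2) assumes nothing about the interior of $X\setminus\Omega$. In particular, we do not need an exhaustion along which the function could be continued step by step.

Both parts follow from one criterion (Proposition \ref{criterion}), which uses the finite-dimensionality of cohomology in degrees less than $n/2$. Write the function as a ratio $s_1/s_0$ of sections of a line bundle. The section $s_1(x)s_0(y)-s_0(x)s_1(y)$ vanishes on the diagonal, so it can be divided by the equations of the diagonal. This division involves the cohomology of the product only in degrees less than $n$, and there each K\"unneth summand has a finite-dimensional factor. Consequently the quotients can be chosen to be \emph{finite} sums of products $u(x)v(y)$, and this forces $s_1/s_0$ to be rational. Reduction to the diagonal is a classical device in this subject \cite{Fal, FH}. Resolutions of the diagonal by exterior products go back to Beilinson \cite{Bei}, and Totaro used them to study partial positivity \cite{Tot}.

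Part (1) gives the following extension properties.

\begin{corollary}\label{cor1}
Let $Y\subset X$ be as in part \textup{(1)}.
\begin{enumerate}
\item Every meromorphic function on a connected open neighborhood of $Y$ in the classical topology extends to $X$.
\item For every vector bundle $F$ on $X$, each formal section of $F$ along $Y$ extends to a Zariski neighborhood of $Y$.
\item If $Y'\subset X'$ is another such pair, then every isomorphism $\widehat X\cong\widehat{X'}$ over $\C$ is induced by an isomorphism of Zariski neighborhoods of $Y$ and $Y'$.
\end{enumerate}
\end{corollary}

It also has the following global consequences.

\begin{corollary}\label{cor2}
Let $Y\subset X$ be as in part \textup{(1)}.
\begin{enumerate}
\item The preimage of $Y$ under any surjective morphism from an irreducible projective variety to $X$ is connected. If $Y$ is smooth, then $\pi_1(Y)\to\pi_1(X)$ is surjective.
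\item The coherent cohomological dimension of $X\setminus Y$ is at most $n-2$ if and only if $Y$ meets every prime divisor of $X$.
\end{enumerate}
\end{corollary}

Section \ref{examples} shows that the bound $n/2$ cannot be lowered. In Section \ref{notample} we replace ampleness by partial ampleness.

\section{Preliminaries}

Here we collect the finiteness theorems that we use and prove the extension criterion. The symbol $\fX$ stands for one of the following two ringed spaces:
\begin{itemize}
\item the completion of $X$ along a nonempty closed subscheme $Y$ (the \emph{formal case});
\item a nonempty open subset of $X$ in the classical topology, with its sheaf of holomorphic functions (the \emph{analytic case}).
\end{itemize}
In the formal case $\cI$ is the ideal of $Y$, $Y_k$ is the subscheme defined by $\cI^k$, and $\fX\times\fX$ is the completion of $X\times X$ along $Y\times Y$. In both cases the maps $\fX\to X$ and $\fX\times\fX\to X\times X$ are flat, and we omit pull-backs under them from the notation. We put $\K:=\C(X)$ and fix a very ample line bundle $L$ on $X$.

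\subsection{Finiteness theorems}

A vector bundle $N$ on a projective scheme $Y$ is called \textbf{$q$-ample} if for every coherent sheaf $G$ we have $H^i(Y,\Sym^kN\otimes G)=0$ for $i>q$ and $k\gg0$. Ample bundles are exactly the $0$-ample ones. The next lemma is the argument of \cite{Har68}; for the partially ample case see also \cite{Hal}.

\begin{lemma}\label{formalfinite}
Let $Y\subset X$ be a local complete intersection of pure dimension $d$ with $q$-ample normal bundle $N$. Then $\dim H^i(\widehat X,\cM)<\infty$ for every line bundle $\cM$ on $\widehat X$ and every $i<d-q$.
\end{lemma}

\begin{proof}
The spaces $H^i(Y_k,\cM)$ are finite-dimensional, so they satisfy the Mittag-Leffler condition, and $H^i(\widehat X,\cM)=\varprojlim H^i(Y_k,\cM)$. The kernel of $\cM|_{Y_{k+1}}\to\cM|_{Y_k}$ is $\cM|_Y\otimes\Sym^kN^*$. By Serre duality on the Gorenstein scheme $Y$, its $i$-th cohomology is dual to
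\[
H^{d-i}(Y,\omega_Y\otimes\cM^{-1}\otimes\Sym^kN).
\]
This vanishes for $d-i>q$ and $k\gg0$. Hence the transition maps of the inverse system are eventually injective.
\end{proof}

In the analytic case we use the finiteness theorem of Andreotti--Grauert and the separation theorem of Andreotti--Vesentini.

\begin{proposition}\label{analyticfinite}
Let $\Omega\subset X$ be a smoothly bounded open set whose Levi form has at least $r\geq1$ negative eigenvalues at every boundary point, and let $\cM$ be a holomorphic line bundle on $\Omega$. Then $\dim H^i(\Omega,\cM)<\infty$ for $i<r$, and $H^r(\Omega,\cM)$ is Hausdorff.
\end{proposition}

\begin{proof}
See \cite{AG} and \cite{AV}; both statements are also proved in \cite[Chapter IV]{HL}.
\end{proof}

\subsection{K\"unneth formula in low degrees}\label{kunneth}

Fix a cover $\{V_i\}$ of $\fX$, finite and affine in the formal case, countable and Stein in the analytic case. For a finite set of indices $\alpha$, let $V_\alpha$ be the corresponding intersection. For a line bundle $\cM$ on $\fX$, let $C^\bullet(\cM)$ be its alternating \v Cech complex. For a coherent sheaf $\mathcal G$ on $\fX\times\fX$, put
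\[
\widehat T^p(\mathcal G):=\bigoplus_{a+b=p}\ \prod_{|\alpha|=a+1,\ |\beta|=b+1}\Gamma(V_\alpha\times V_\beta,\mathcal G),
\]
with the total \v Cech differential $\delta$. Each $\widehat T^p$ is an exact functor, since the sets $V_\alpha\times V_\beta$ are affine or Stein. Exterior multiplication of sections gives an inclusion of complexes
\begin{equation}\label{incl}
C^\bullet(\cM)\otimes_\C C^\bullet(\cM)\subset\widehat T^\bullet(\cM\boxtimes\cM),
\end{equation}
where the tensor product on the left is the algebraic one.

Put $r:=\lceil n/2\rceil$. We say that $\fX$ satisfies \textbf{condition $(*)$} if for every line bundle $\cM$ on $\fX$ the spaces $H^i(\fX,\cM)$ with $i<r$ are finite-dimensional and, in the analytic case, $H^r(\fX,\cM)$ is Hausdorff.

\begin{lemma}\label{kunnethlemma}
If $\fX$ satisfies $(*)$, then \eqref{incl} induces an isomorphism on cohomology in all degrees $p\leq n-1$.
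\end{lemma}

\begin{proof}
\emph{Formal case.} The complex $\widehat T^\bullet(\cM\boxtimes\cM)$ is the inverse limit of the complexes $C^\bullet(\cM|_{Y_k})\otimes C^\bullet(\cM|_{Y_k})$. These have surjective transition maps and finite-dimensional cohomology. Writing $H^a_k:=H^a(Y_k,\cM)$ and $H^a:=\varprojlim H^a_k=H^a(\fX,\cM)$, we obtain
\[
H^p\bigl(\widehat T^\bullet(\cM\boxtimes\cM)\bigr)=\bigoplus_{a+b=p}\varprojlim_k\,(H^a_k\otimes H^b_k).
\]
If $a+b\leq n-1$, then one of the indices, say $a$, is less than $r$. So $H^a$ is finite-dimensional and injects into $H^a_k$ for $k\gg0$. By the Mittag-Leffler condition, for each $k$ the image of $H^a_l\to H^a_k$ equals the image of $H^a$ when $l\gg k$. Thus $(H^a_k)$ is pro-isomorphic to the constant system $H^a$, and
\[
\varprojlim\,(H^a_k\otimes H^b_k)=\varprojlim\,(H^a\otimes H^b_k)=H^a\otimes H^b.
\]

\emph{Analytic case.} Now $C:=C^\bullet(\cM)$ is a complex of nuclear Fr\'echet spaces. We use two standard facts \cite[Chapter IX, \S5]{Dem}: $\widehat T^\bullet(\cM\boxtimes\cM)=C\hot C$, and the completed tensor product is exact on nuclear Fr\'echet spaces.

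Choose cocycles representing bases of $H^i(C)$, $i<r$. They span a finite-dimensional subcomplex $H\subset C$. The quotient $C':=C/H$ is exact in degrees less than $r$, and its space $B^r$ of coboundaries in degree $r$ is closed by $(*)$. Hence
\[
0\to C'^{\,0}\to\dots\to C'^{\,r-1}\to B^r\to0
\]
is a closed exact subcomplex of $C'$. The quotient $C''$ of $C'$ by it vanishes in degrees less than $r$. By exactness of $\hot$, the map $C'\hot C'\to C''\hot C''$ is a quasi-isomorphism. So $C'\hot C'$ is exact in degrees less than $2r$. The same holds for $C'\otimes C'$.

Finite-dimensional subspaces are complemented, so the surjections $C\otimes C\to C'\otimes C'$ and $C\hot C\to C'\hot C'$ have the same kernel $H\otimes C+C\otimes H$. In degrees less than $2r$ this kernel therefore computes the cohomology of both sides of \eqref{incl}. It remains to note that $2r\geq n$.
\end{proof}

\subsection{Resolution of the diagonal}

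Let $\Delta\subset X\times X$ be the diagonal, $\cI_\Delta$ its ideal, and $\eta$ its generic point. The residue field of $\eta$ is $\K$. We write $E(\eta)$ for the fiber at $\eta$ of a vector bundle $E$.

\begin{lemma}\label{diagonal}
There exist an exact sequence
\[
0\to E^0\xrightarrow{\ \partial\ }E^1\xrightarrow{\ \partial\ }\dots\xrightarrow{\ \partial\ }E^n,\qquad E^j=(L^{m_j}\boxtimes L^{m_j})^{\oplus b_j},
\]
on $X\times X$, a section $e\in\Gamma(X\times X,E^n)$, and a $\K$-linear form $\lambda\colon E^n(\eta)\to\K$ such that:
\begin{enumerate}
\item $\cI_\Delta\cdot e\subset\partial E^{n-1}$;
\item $\lambda(e(\eta))=1$, and $\lambda$ vanishes on the image of $E^{n-1}(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $G:=\mathcal Ext^n(\cO_\Delta,\cO_{X\times X})$ is a line bundle on $\Delta$. Choose a left resolution $P_\bullet\to G$ in which $P_j$ is a finite sum of copies of $L^{-m_j}\boxtimes L^{-m_j}$, with $m_j$ so large that $E^j:=P_j^*$ has no higher cohomology. Since $G$ has projective dimension $n$, the image $S$ of $P_n\to P_{n-1}$ is locally free. So $S^*$ is a subbundle of $E^n$. The sheaf $\mathcal Ext^i(G,\cO_{X\times X})$ is zero for $i\neq n$ and equals $\cO_\Delta$ for $i=n$. Dualizing therefore gives an exact sequence
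\[
0\to E^0\to\dots\to E^{n-1}\to S^*\to\cO_\Delta\to0.
\]
As the $E^j$ have no higher cohomology, $H^1(X\times X,\partial E^{n-1})=0$. Hence $1\in\Gamma(\cO_\Delta)$ lifts to a section $e$ of $S^*$, and (1) holds. For $\lambda$ take any extension to $E^n(\eta)$ of the linear form $S^*(\eta)\to\K$ induced by $S^*\to\cO_\Delta$.
\end{proof}

\subsection{Extension criterion}

Fix a line bundle $\cM$ on $\fX$ and the data of Lemma \ref{diagonal}. For $0\leq j\leq n$ put
\begin{align*}
\widehat A^{j,\bullet}&:=\widehat T^\bullet\bigl((\cM\boxtimes\cM)\otimes E^j\bigr),\\
A^{j,\bullet}&:=\bigl(C^\bullet(\cM\otimes L^{m_j})\otimes_\C C^\bullet(\cM\otimes L^{m_j})\bigr)^{\oplus b_j}\subset\widehat A^{j,\bullet}.
\end{align*}
The differentials $\partial$ and $\delta$ of $\widehat A$ commute. The entries of the matrices $\partial$ and of the vector $e$ belong to spaces
\[
\Gamma(X\times X,L^m\boxtimes L^m)=\Gamma(X,L^m)\otimes_\C\Gamma(X,L^m).
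\]
In particular, $A$ is stable under $\partial$.

\begin{lemma}\label{division}
Suppose that $\fX$ satisfies $(*)$. If $x\in A^{n,0}$, $\delta x=0$ and $x\in\partial\widehat A^{n-1,0}$, then $x\in\partial A^{n-1,0}$.
\end{lemma}

\begin{proof}
The sequences $0\to\widehat A^{0,p}\to\dots\to\widehat A^{n,p}$ are exact. By descending induction on $j$ we find $y_j\in\widehat A^{j,n-1-j}$, $0\leq j\leq n-1$, with
\begin{equation}\label{zigzag}
\partial y_{n-1}=x,\qquad \partial y_{j-1}=\delta y_j\quad(1\leq j\leq n-1),\qquad \delta y_0=0.
\end{equation}
Indeed, $\partial\delta y_j=\delta\partial y_j=0$ at each step, and the last equality follows from the injectivity of $\partial$ on $\widehat A^{0,n}$. For $j\leq n-2$ and $z\in\widehat A^{j,n-2-j}$, the substitution
\begin{equation}\label{move}
(y_j,\,y_{j+1})\longmapsto(y_j-\delta z,\ y_{j+1}-\partial z)
\end{equation}
preserves \eqref{zigzag}.

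We now move $y_0,y_1,\dots$ into $A$ one after another. Suppose that $y_i\in A$ for all $i<j$. If $j=0$, put $u:=0$. If $j\geq1$, then $\delta y_j=\partial y_{j-1}$ is a cocycle of $A^{j,\bullet}$ of degree $n-j\leq n-1$ which is a coboundary in $\widehat A^{j,\bullet}$. By injectivity in Lemma \ref{kunnethlemma}, applied to $\cM\otimes L^{m_j}$, it equals $\delta u$ with $u\in A^{j,n-1-j}$. In both cases $y_j-u$ is a cocycle of degree at most $n-1$. By surjectivity in Lemma \ref{kunnethlemma}, $y_j-u=v+\delta z$ with $v\in A$ and $z\in\widehat A^{j,n-2-j}$.

For $j\leq n-2$ we apply \eqref{move} and obtain $y_j\in A$. For $j=n-1$ the element $z$ has \v Cech degree $-1$, so it is zero and $y_{n-1}\in A$.
\end{proof}

\begin{proposition}\label{criterion}
If $\fX$ satisfies $(*)$, then every meromorphic function on $\fX$ comes from $\K$.
\end{proposition}

\begin{proof}
Let $f$ be meromorphic on $\fX$. The local rings of $\fX$ are regular, hence factorial, so the coherent ideal of denominators of $f$ is invertible. Let $\cM$ be its inverse. Then $f=s_1/s_0$ with $s_0,s_1\in\Gamma(\fX,\cM)$, where $s_0$ is nowhere a zero divisor. Put
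\[
x:=(s_1\otimes s_0-s_0\otimes s_1)\cdot e\in A^{n,0}.
\]
This is a global section, so $\delta x=0$. The first factor restricts to zero on the diagonal, so it is a section of $\cI_\Delta\cdot(\cM\boxtimes\cM)$. By Lemma \ref{diagonal}(1) and the exactness of $\widehat T^0$, we have $x\in\partial\widehat A^{n-1,0}$. Lemma \ref{division} gives $x=\partial y$ with $y\in A^{n-1,0}$.

Let $W$ be the product over $i$ of the spaces of meromorphic sections of $\cM$ on $V_i$. It is a vector space over $\K$. A nonzero rational section of $L$ identifies each $\Gamma(X,L^m)$ with a subspace of $\K$, each $C^0(\cM\otimes L^m)$ with a subspace of $W$, and $E^j(\eta)$ with $\K^{b_j}$. The projection $W\otimes_\C W\to W\otimes_\K W$ then defines maps
\[
\Phi\colon A^{j,0}\to(W\otimes_\K W)\otimes_\K E^j(\eta).
\]
These maps are defined on $A$ only, not on $\widehat A$; this is why Lemma \ref{division} was needed.

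On $W\otimes_\K W$, an element $\sum g_i\otimes h_i$ of $\K\otimes_\C\K$ acts as multiplication by its restriction $\sum g_ih_i$ to the diagonal. Hence $\Phi\circ\partial=(\mathrm{id}\otimes\partial(\eta))\circ\Phi$, and
\[
(s_1\otimes s_0-s_0\otimes s_1)\otimes e(\eta)=(\mathrm{id}\otimes\partial(\eta))\,\Phi(y).
\]
Applying $\mathrm{id}\otimes\lambda$ and using Lemma \ref{diagonal}(2), we get
\[
s_1\otimes s_0=s_0\otimes s_1\quad\text{in }W\otimes_\K W.
\]
So the vectors $s_0,s_1\in W$ are linearly dependent over $\K$. Since $s_0\neq0$, we have $s_1=gs_0$ with $g\in\K$, that is, $f=g$.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Case of a subvariety}
Since $2d\geq n$, we have $d\geq r=\lceil n/2\rceil$. By Lemma \ref{formalfinite} with $q=0$, the completion $\widehat X$ satisfies $(*)$. Proposition \ref{criterion} gives $K(\widehat X)=\C(X)$. \qed

\subsection{Case of an open set}
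The Levi form has at least $r$ negative eigenvalues at each boundary point. By Proposition \ref{analyticfinite}, $\Omega$ satisfies $(*)$, and Proposition \ref{criterion} applies again. \qed

\subsection{Proofs of the corollaries}
The deductions from the G3 property are standard (compare \cite{Bad, Har70, Spe}); we include them for completeness. For $y\in Y$ the ring $\cO_{\widehat X,y}$ is faithfully flat over $\cO_{X,y}$, and so
\begin{equation}\label{flat}
\K\cap\cO_{\widehat X,y}=\cO_{X,y}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor1}]
(1) Write the function as a ratio $s_1/s_0$ of sections of a holomorphic line bundle. By GAGA on the schemes $Y_k$, the bundle and the sections define a line bundle and sections on $\widehat X$. By the Main Theorem there are $a,b\in\Gamma(X,L^m)$, $a\neq0$, such that $as_1-bs_0$ vanishes on every $Y_k$. By the identity theorem it vanishes on the whole neighborhood.

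(2) The coordinates of a formal section in a rational frame of $F$ belong to $K(\widehat X)=\K$. So the section is rational, and it is regular at the points of $Y$ by \eqref{flat}.

(3) The isomorphism identifies $\C(X)=K(\widehat X)$ with $\C(X')=K(\widehat{X'})$. By \eqref{flat} it also identifies the local rings of $X$ and $X'$ at corresponding points of $Y$ and $Y'$. So $Y$ lies in the open set on which the resulting birational map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
(1) The preimage of a G3 subscheme under a proper surjective morphism of irreducible varieties is G3 \cite[Theorem 2.7]{HM}. Its ring of formal meromorphic functions is a field, so it is connected. If $Y$ is smooth, the image of $\pi_1(Y)$ has finite index in $\pi_1(X)$; by Napier and Ramachandran \cite{NR}, this holds for every connected submanifold of positive dimension with ample normal bundle. The corresponding connected finite cover has a section over $Y$, and the preimage of $Y$ in it is connected. So the cover has degree one.

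(2) Put $U:=X\setminus Y$. If $U$ contains a prime divisor $D$ of $X$, then $H^{n-1}(U,\omega_D)\neq0$. Suppose that it contains none. Then $\Gamma(X,F)=\Gamma(\widehat X,F)$ for every vector bundle $F$, by Corollary \ref{cor1}(2). By formal duality \cite[Chapter III, Theorem 3.3]{Har70}, $\Gamma(\widehat X,\omega_X\otimes L^m)$ is the dual of $H^n_Y(X,L^{-m})$. Hence $H^n_Y(X,L^{-m})\to H^n(X,L^{-m})$ is bijective. For $m>0$ we have $H^{n-1}(X,L^{-m})=0$, so the local cohomology sequence gives $H^i(U,L^{-m})=0$ for $i\geq n-1$. Every coherent sheaf on $U$ is a quotient of a sum of such line bundles, and we conclude by descending induction on $i$.
\end{proof}

\section{Examples}\label{examples}

The following construction is a form of Hartshorne's example of a G2 subvariety which is not G3 \cite[Chapter V]{Har70}. Let $1\leq d<n/2$. Take an abelian variety $X'$ of dimension $n$, a point $\tau\in X'$ of order two, and the quotient $\pi\colon X'\to X:=X'/\langle\tau\rangle$. Let $\sigma=(\sigma_1,\dots,\sigma_{n-d})$ be general sections of a very ample line bundle on $X'$, and put $Y':=\{\sigma=0\}$. Vanishing at both $x$ and $x+\tau$ imposes $2(n-d)>n$ conditions on $\sigma$. Therefore $Y'\cap(Y'+\tau)=\emptyset$.

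\subsection*{Subvarieties}
The map $\pi$ embeds $Y'$ onto a connected submanifold $Y\subset X$ with ample normal bundle, and it identifies the two formal completions. Thus $K(\widehat X)\supset\C(X')\supsetneq\C(X)$.

\subsection*{Open sets}
Give the line bundle a metric with curvature form $\theta>0$, and put $\Omega':=\{|\sigma|^2<\varepsilon\}$. For small $\varepsilon$ this is a smoothly bounded domain which $\pi$ maps isomorphically onto a domain $\Omega\subset X$. Off $Y'$, the complex Hessian of $\log|\sigma|^2$ equals $-\theta$ on the kernel of the differential of the map $[\sigma]$ to $\mathbb P^{n-d-1}$. This kernel has dimension at least $d+1$, so the Levi form of $\partial\Omega'$ has at least $d$ negative eigenvalues. Every element of $\C(X')\setminus\C(X)$ gives a meromorphic function on $\Omega$ that is not rational on $X$.

\medskip
This proves that both parts of the Main Theorem are sharp.

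\begin{proposition}\label{sharp}
For all integers $n,d$ with $1\leq d<n/2$ there is a projective $n$-fold $X$ containing:
\begin{enumerate}
\item a connected $d$-dimensional submanifold with ample normal bundle which is not G3;
\item a smoothly bounded domain with at least $d$ negative Levi eigenvalues at each boundary point which carries a non-rational meromorphic function.
\end{enumerate}
\end{proposition}

\section{Partially ample normal bundles}\label{notample}

Lemma \ref{formalfinite} and Proposition \ref{criterion} show at once that a local complete intersection of pure dimension $d$ with $q$-ample normal bundle is G3 if $2d-n\geq2q$. For nef normal bundles the right-hand side can be halved. Bounds of this type in homogeneous spaces go back to Faltings \cite{Fal}.

\begin{proposition}\label{nef}
Let $Y\subsetneq X$ be a connected submanifold of dimension $d$ whose normal bundle $N$ is nef and $q$-ample. If $2d-n\geq q$, then $Y$ is G3 in $X$.
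\end{proposition}

This bound is sharp for every $q$: multiply the pair of Proposition \ref{sharp}(1) with $n=2d+1$ by $\mathbb P^q$.

In the proof we resolve the thickenings $Y_k$ instead of the diagonal. Put $c:=n-d$, so that $d-q\geq c\geq1$.

\begin{lemma}\label{uniform}
There are integers $m_0,\dots,m_{c-1}$ such that $L^m$ has no higher cohomology for $m\geq\min m_j$, and such that for every $k\geq1$ there is an exact sequence on $X$
\[
0\to F_k^0\xrightarrow{\ \partial\ }\dots\xrightarrow{\ \partial\ }F_k^{c}\to\cO_{Y_k}\to0,
\]
where $F_k^c$ is a vector bundle and $F^j_k$ is a finite sum of copies of $L^{m_j}$ for $j<c$.
\end{lemma}

\begin{proof}
The sheaf $G_k:=\mathcal Ext^c(\cO_{Y_k},\cO_X)$ is filtered by the sheaves $\det N\otimes\Sym^jN$, $0\leq j<k$. Since $N$ is nef, Griffiths' vanishing theorem \cite[Section 7.3]{Laz} says that $\omega_Y\otimes\det N\otimes\Sym^jN\otimes B$ has no higher cohomology for any ample line bundle $B$. Hence the Castelnuovo--Mumford regularity of $G_k$ with respect to $L$ is bounded independently of $k$.

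Let $\cO_X$ be $\mu_0$-regular, $\mu_0\geq0$. If $G$ is $\mu$-regular, then the evaluation map $\Gamma(G\otimes L^\mu)\otimes L^{-\mu}\to G$ is surjective, and it is surjective on sections after twisting by $L^t$, $t\geq\mu$. The long exact sequence shows that its kernel is $(\mu+\mu_0+1)$-regular. Applying this $c$ times, we obtain the first $c$ terms of a resolution of $G_k$ by sums of $L^{-m_j}$, with large $m_j$ independent of $k$. The last kernel is locally free, because $G_k$ is Cohen--Macaulay of codimension $c$. The dual complex resolves $\mathcal Ext^c(G_k,\cO_X)=\cO_{Y_k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nef}]
Let $f=s_1/s_0\in K(\widehat X)$, with $s_i\in\Gamma(\widehat X,\cM)$.

\emph{Step 1: reduction to a section of a power of $L$.} This is the usual proof of the G2 property \cite{Har68, Hal}. Since $q<d$, Serre duality gives $\Gamma(Y,B\otimes\Sym^kN^*)=0$ for every line bundle $B$ and $k\gg0$. For a pseudoeffective divisor $\xi$ there is an ample divisor $H$ such that $k\xi+H$ has a nonzero section for all $k>0$ \cite[Chapter V, \S1]{Nak}. So the tautological class of $\mathbb P(N^*)$ is not pseudoeffective. As the pseudoeffective cone is closed, there is a constant $C$ with
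\[
\Gamma\bigl(Y,(\cM\otimes L)^b\otimes\Sym^kN^*\bigr)=0\quad\text{for }b\geq1,\ k>Cb.
\]
Summing the dimensions over $k\leq Cb$ gives $h^0(\widehat X,(\cM\otimes L)^b)=O(b^n)$. Thus for $b\gg0$ the map
\[
\Gamma(X,L^b)^{\oplus(b+1)}\to\Gamma(\widehat X,(\cM\otimes L)^b),\qquad(a_i)\mapsto\sum a_is_1^is_0^{b-i},
\]
has a nonzero kernel, and $f$ satisfies a nontrivial equation $\sum a_if^i=0$. Let $a$ be its leading coefficient. Then $s:=af$ is locally integral over the normal rings $\cO_{\widehat X,y}$, so $s\in\Gamma(\widehat X,L^b)$. It suffices to prove that $s$ is rational.

\emph{Step 2: division with coefficients in a fixed space.} We construct finite-dimensional subspaces
\[
W_j\subset C^{c-1-j}(L^{m_j+b}),\qquad 0\leq j\leq c-1,
\]
independent of $k$. Put $R_0:=0$, and for $j\geq1$ let $R_j$ be the span of the products $\Gamma(X,L^{m_j-m_{j-1}})\cdot W_{j-1}$. The space $H^{c-1-j}(\widehat X,L^{m_j+b})$ is finite-dimensional by Lemma \ref{formalfinite}. So we can choose a finite-dimensional $W_j$ such that every cochain $y$ with $\delta y\in R_j$ lies in $W_j+\operatorname{im}\delta$.

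Fix $k$. By Lemma \ref{uniform}, $H^1(X,\partial F_k^{c-1}\otimes L^t)=0$ for $t\geq0$. Hence $1\in\Gamma(\cO_{Y_k})$ lifts to $e_k\in\Gamma(X,F_k^c)$, and $s|_{Y_k}$ lifts to $t_k\in\Gamma(X,F_k^c\otimes L^b)$. The formal section $se_k-t_k$ maps to zero in $\cO_{Y_k}\otimes L^b$. As in \eqref{zigzag}, there are cochains $y_j\in C^{c-1-j}(F_k^j\otimes L^b)$ with
\[
\partial y_{c-1}=se_k-t_k,\qquad\partial y_{j-1}=\delta y_j,\qquad\delta y_0=0.
\]
If all coordinates of $y_{j-1}$ lie in $W_{j-1}$, then those of $\delta y_j$ lie in $R_j$. Using \eqref{move} for $j=0,1,\dots$ in turn, we arrange that all coordinates of $y_{c-1}$ lie in $W_{c-1}$.

\emph{Step 3: Krull's theorem.} Fix a point $p\in Y$ and a chart $V_i\ni p$, and trivialize $L$ near $p$. Put $\cO:=\cO_{X,p}$. Let $M\subset\cO_{\widehat X,p}$ be the $\cO$-submodule generated by $1$, by $s$, and by the germs at $p$ of the $V_i$-components of the elements of $W_{c-1}$. It is finitely generated and independent of $k$.

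The equality $se_k-t_k=\partial y_{c-1}$ holds in $(F_k^c)_p\otimes_\cO M$, with $y_{c-1}\in(F_k^{c-1})_p\otimes_\cO M$. Projecting to $(\cO/\cI^k)\otimes_\cO M=M/\cI^kM$, we obtain $s\in\cO+\cI^kM$ for every $k$. By Krull's intersection theorem for the module $M/\cO$, the germ of $s$ at $p$ belongs to $\cO$. Since $\widehat X$ is regular and connected, a meromorphic section is determined by one germ. Hence $s$ is rational.
\end{proof}

\subsection*{Positive characteristic}
The formal case of Proposition \ref{criterion} holds, with the same proof, over any algebraically closed field. Lemma \ref{formalfinite}, however, uses the identification $(\Sym^kN^*)^*\cong\Sym^kN$, which requires characteristic zero. We make no claim about ample normal bundles in characteristic $p$.

\end{document}
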